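\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aff}{Aff}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mydef}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{eg}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\title[Transitivity of amenable extensions]{Approximate semigroups and transitivity of amenable extensions of hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which bunched H\"older extensions of a hyperbolic basic set by a connected amenable Lie group are topologically transitive. We deduce the stable transitivity conjecture of Melbourne, Ni\c{t}ic\u{a} and T\"or\"ok for these extensions. For groups of polynomial growth, which include all nilpotent and Euclidean groups, bunching is automatic and the conjecture holds in full. The proof applies Fish's geometric approach to Schreiber's theorem to the set of values of the cocycle.
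\end{abstract}

\maketitle

\section{\textbf{Introduction}}

This paper is about skew products over hyperbolic systems. Let $f$ be a $C^1$ diffeomorphism and let $X$ be a \textit{basic set}, that is, an infinite compact locally maximal hyperbolic set on which $f$ is transitive. A H\"older map $\beta$ from $X$ to a connected Lie group $\Gamma$ is called a \textit{cocycle}. It defines the extension
\[
f_\beta:X\times\Gamma\to X\times\Gamma,\qquad f_\beta(x,g)=(fx,\,g\beta(x)).
\]
We call $f_\beta$, and also $\beta$, \textit{transitive} if the forward orbit of every non-empty open set is dense. The cocycles $c(x)^{-1}\beta(x)c(fx)$, with $c$ H\"older, are \textit{cohomologous} to $\beta$, and they define conjugate extensions.

A proper subsemigroup of $\Gamma$ with non-empty interior is never dense. Hence $\beta$ is not transitive if it is cohomologous to a cocycle with values in such a semigroup. Melbourne, Ni\c{t}ic\u{a} and T\"or\"ok \cite{MNT1} conjectured that this is typically the only obstruction:
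\begin{quote}
\textit{Among the cocycles which are not cohomologous to a cocycle with values in a maximal subsemigroup with non-empty interior, a H\"older open and dense set is transitive.}
\end{quote}
The conjecture is also stated under the assumption that the cocycles have subexponential growth, see \cite{MNT3,NT2}.

For compact groups the conjecture follows from the work of Brin \cite{Br}, Field and Parry \cite{FP}, and Field, Melbourne and T\"or\"ok \cite{FMT}. For $\bR^n$ it was proved by Ni\c{t}ic\u{a} and Pollicott \cite{NP} and, over general basic sets, in \cite{FMT}. It is known for the Euclidean groups $SE(n)$ with $n$ even \cite{MN,MNT1}, for products of $\bR^n$ with a compact group when $X$ is an attractor \cite{MNT1}, and for the Heisenberg groups \cite{MNT3,NT1}. For $SE(n)$ with $n$ odd, the transitive cocycles were shown to be residual \cite{MNT2}. The review \cite{NT2}, which is the latest account known to us, describes further special cases. To our knowledge the conjecture has remained open for $SE(3)$, for general nilpotent groups, and for solvable groups of exponential growth.

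We prove the conjecture for every connected Lie group of polynomial growth. These are the only groups which admit a transitive cocycle of subexponential growth. More generally, we prove it for every connected amenable Lie group, and so for every solvable one, within the open set of bunched cocycles. Both results rest on a necessary and sufficient condition for the transitivity of a single extension.

The main idea comes from the theory of approximate subgroups. By a theorem of Schreiber \cite{S}, an infinite discrete approximate subgroup of $\bR^d$ is relatively dense around a subspace. Fish \cite{F} gave a geometric proof in two steps. First, adding a point to itself repeatedly produces an asymptotic direction, so the asymptotic directions confine the set up to a bounded error. Second, a finite, well spread family of long elements moves any distant point closer to a given target. Orbit segments in $X$ can be concatenated, so the values of a cocycle form an approximate semigroup. We carry out Fish's two steps in a normal vector subgroup of $\Gamma$, and argue by induction on the dimension. The second step produces recurrent orbits, and the first step identifies the obstruction when the second is not available.

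\begin{remark}
Two other ingredients are borrowed. The passage from recurrence to transitivity (Lemma \ref{brin}) is Brin's argument \cite{Br}. Lemma \ref{mane} is an affine version of the Ma\~n\'e--Conze--Guivarc'h lemma, and its proof by penalised pseudo-orbits follows the method of \cite{Bo,ST}. We do not treat cocycles of exponential growth in non-amenable groups.
\end{remark}

\section{\textbf{Main Results}}

We fix $\alpha\in(0,1]$. All cocycles are $\alpha$-H\"older, and the space of cocycles carries the $\alpha$-H\"older topology. For $n\in\bZ$ we define $\beta(n,x)$ by $f_\beta^n(x,g)=(f^nx,g\beta(n,x))$. Put
\[
W^s_r(x)=\{y\in X \mid d(f^nx,f^ny)\le r \text{ for all } n\ge0\},
\]
and define $W^u_r(x)$ in the same way using $f^{-1}$. We fix an adapted metric and constants $\lambda<1$, $K$, $r_0>0$ for which the following standard facts hold (see \cite{KH}, and \cite{ST} for the last estimate).
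\begin{itemize}
\item[(H1)] If $y\in W^s_{r_0}(x)$ then $d(fx,fy)\le\lambda d(x,y)$. The same holds for $W^u_{r_0}(x)$ and $f^{-1}$.
\item[(H2)] If $d(x,y)$ is small, then $W^u_{r_0}(x)\cap W^s_{r_0}(y)$ is a single point $[x,y]$. It depends continuously on $(x,y)$ and lies within $Kd(x,y)$ of $x$ and of $y$.
\item[(H3)] If $x_0,\dots,x_n\in X$ and all $d_i=d(fx_i,x_{i+1})$ are small, then some $y\in X$ satisfies $d(f^jy,x_j)\le K\sum_i\lambda^{|i-j|}d_i$ for $0\le j\le n$.
\end{itemize}
A cocycle is \textit{bunched} if there are $C$ and $1\le\kappa<\lambda^{-\alpha}$ such that
\begin{equation}\label{bunch}
\|\Ad\beta(n,x)\|\le C\kappa^{|n|}\qquad(n\in\bZ,\ x\in X).
\end{equation}
This is an open condition, with locally uniform constants, and it passes to quotients of $\Gamma$. A cocycle has \textit{subexponential growth} if \eqref{bunch} holds for every $\kappa>1$ with some $C=C(\kappa)$.

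\subsection{A criterion for transitivity}

Let $\Aff$ be the group of increasing affine maps of $\bR$. By an \textit{affine action} of $\Gamma$ we mean a continuous homomorphism $\rho:\Gamma\to\Aff$ without a common fixed point. We write $\rho(g)t=e^{\omega(g)}t+B(g)$. The image of $\rho$ is either the group of translations or all of $\Aff$. In the second case $\omega$ is one of the finitely many weights of the adjoint representation.

\begin{mydef}
Let $\beta$ be a cocycle.
\begin{itemize}
\item It is \textit{reducible} if there are a closed subgroup $L\ne\Gamma$ and an $\alpha$-H\"older map $\sigma:X\to L\backslash\Gamma$ with $\sigma(fx)=\sigma(x)\beta(x)$.
\item It is \textit{separated} if there are an affine action $\rho$ and an $\alpha$-H\"older function $u:X\to\bR$ with $\rho(\beta(x))u(fx)\ge u(x)$.
\end{itemize}
\end{mydef}

The set $S_\rho=\{g\mid\rho(g)0\ge0\}$ is a maximal subsemigroup with non-empty interior, as one checks directly in the image of $\rho$. Let $c$ be a one-parameter subgroup such that $\rho(c(t))$ is the translation by $t$. If $\beta$ is separated by $\rho$ and $u$, then the cohomologous cocycle $c(u(x))^{-1}\beta(x)c(u(fx))$ takes values in $S_\rho$.

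\begin{thm}\label{main}
Let $\Gamma$ be a connected amenable Lie group and let $\beta$ be a bunched cocycle. Then $f_\beta$ is transitive if and only if $\beta$ is neither reducible nor separated.
\end{thm}

In the nilpotent case the criterion takes a simple form.

\begin{corol}\label{nil}
Let $\Gamma$ be a connected nilpotent Lie group. A cocycle is transitive if and only if its projection to $\Gamma/\overline{[\Gamma,\Gamma]}$ is transitive.
\end{corol}

Locally constant cocycles give a statement about semigroups. The closest earlier results are due to Lawson \cite{La}, for semigroups with interior points in solvable groups, and to Abels and Vinberg \cite{AV}, for nilpotent groups.

\begin{corol}\label{semi}
A finite subset $S$ of a connected amenable Lie group generates a dense subsemigroup if and only if it generates a dense subgroup and there is no affine action $\rho$ and $t\in\bR$ with $\rho(s)t\ge t$ for all $s\in S$.
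\end{corol}

\begin{eg}
The maps $2t$, $t/3$ and $t+1$ generate a dense subgroup of $\Aff$, and a dense subsemigroup of its abelianisation. They all map $[0,\infty)$ into itself. So homomorphisms to $\bR$ do not suffice in Corollary \ref{semi}. Amenability cannot be dropped either. The group $SL_2(\bR)$ has no affine action, but two suitable matrices with positive entries generate a dense subgroup of it.
\end{eg}

\subsection{Stable transitivity}

\begin{thm}\label{conj}
Let $\Gamma$ be a connected amenable Lie group. Let $\mathcal U$ be the set of bunched cocycles which are not cohomologous to a cocycle with values in a maximal subsemigroup with non-empty interior. Then $\mathcal U$ has a dense subset which is open in the space of all cocycles and consists of transitive cocycles.
\end{thm}

Together with the next proposition, this settles the conjecture for cocycles of subexponential growth.

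\begin{prop}\label{poly}
If a connected Lie group $\Gamma$ has polynomial growth, then it is amenable and every cocycle has subexponential growth, and hence is bunched. Otherwise no cocycle of subexponential growth is transitive.
\end{prop}

In the two best known open cases we also obtain the smooth version.

\begin{corol}\label{smooth}
Let $f$ be smooth and $2\le r<\infty$. If $\Gamma$ is a simply connected nilpotent Lie group, or $\Gamma=SE(n)$ with $n\ge3$ odd, then the conjecture holds for $C^r$ cocycles in the $C^r$ topology.
\end{corol}

\section{\textbf{Transitivity of a single extension}}

Let $\beta$ be a bunched cocycle. We give $\Gamma$ a left invariant Riemannian metric and write $|g|$ for the distance from $g$ to $1$. The letter $C$ denotes various constants.

For $y\in W^s_{r_0}(x)$ put $\pi_n=\beta(n,x)\beta(n,y)^{-1}$. Then $\pi_{n+1}\pi_n^{-1}$ is the conjugate of $\beta(f^nx)\beta(f^ny)^{-1}$ by $\beta(n,x)$, so $|\pi_{n+1}\pi_n^{-1}|\le C(\kappa\lambda^\alpha)^nd(x,y)^\alpha$. Hence the \textit{holonomy} $h^s(x,y)=\lim\pi_n$ exists and is continuous, $|h^s(x,y)|\le Cd(x,y)^\alpha$, and
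\begin{equation}\label{hol}
h^s(x,y)\beta(n,y)=\beta(n,x)h^s(f^nx,f^ny)\qquad(n\ge0).
\end{equation}
Negative times give $h^u(x,y)$ for $y\in W^u_{r_0}(x)$, with the analogous properties. For $z=(x,g)$ we define the local leaves
\[
W^*_r(z)=\{(y,gh^*(x,y))\mid y\in W^*_r(x)\},\qquad *=s,u .
\]
By \eqref{hol}, $f_\beta$ contracts stable leaves into stable leaves, and $f_\beta^{-1}$ does the same for unstable leaves. The group $\Gamma$ acts on $X\times\Gamma$ by left translations, which commute with $f_\beta$ and permute the leaves. We call $f_\beta$ \textit{non-wandering} if all of its points are non-wandering.

\begin{lemma}\label{brin}
If $f_\beta$ is non-wandering and $\beta$ is not reducible, then $f_\beta$ is transitive.
\end{lemma}
\begin{proof}
Since $f_\beta$ is non-wandering, points recurrent in both time directions are dense, and it suffices to show that every non-empty invariant open set $O$ is dense. If $z\in O$ is recurrent, then every point on a local leaf of $z$ has an iterate in $O$, so it lies in $O$. By (H2) and the continuity of holonomies, $\overline O$ contains the small local leaves of all its points. Thus the fibres $O_x=\{g\mid(x,g)\in\overline O\}$ satisfy
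\[
O_{fx}=O_x\beta(x),\qquad O_y=O_x\,h^u(x,[x,y])\,h^s([x,y],y)\quad\text{for $y$ near $x$}.
\]
Fix $x_0$. The set of $x$ for which $O_x$ is a right translate of $O_{x_0}$ is open, closed and invariant, so it is $X$. Put $L=\{\gamma\mid O_{x_0}\gamma=O_{x_0}\}$. Then $\sigma(x)=\{\gamma\mid O_{x_0}\gamma=O_x\}$ is an $\alpha$-H\"older map to $L\backslash\Gamma$ with $\sigma(fx)=\sigma(x)\beta(x)$. Hence $L=\Gamma$ and $\overline O=X\times\Gamma$.
\end{proof}

The next lemma detects separation.

\begin{lemma}\label{mane}
Let $\rho$ be an affine action and let $C_0$ satisfy
\begin{equation}\label{bound}
\rho(\beta(n,x))C_0\ge-C_0\qquad(n\ge0,\ x\in X).
\end{equation}
Then $\beta$ is separated by $\rho$ and a function $u$ with $|u|\le C_0$. The H\"older constant of $u$ is bounded in terms of $C_0$, the H\"older norm of $\rho\circ\beta$, and the constants in \eqref{bunch}.
\end{lemma}
\begin{proof}
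Put $T_x=\rho(\beta(x))^{-1}$, and let $M$ be large. For a sequence $x_0,\dots,x_n$ in $X$, with $d_j=d(fx_j,x_{j+1})$, define
\[
t_0=-C_0,\qquad t_{j+1}=T_{x_j}(t_j)-Md_j^\alpha .
\]
We claim that $t_n\le C_0$. Otherwise take a shortest sequence with $t_n>C_0$. Then $|t_j|\le C_0$ for $j<n$, since if $t_j<-C_0$ we could delete $x_0,\dots,x_{j-1}$. So $Md_j^\alpha\le C$ for all $j$, and (H3) gives a shadowing orbit $y_j=f^jy$. Put $s_0=-C_0$ and $s_{j+1}=T_{y_j}(s_j)$. By \eqref{bound}, $s_n\le C_0$. Let $w_j$ be the slope of $T_{y_{n-1}}\cdots T_{y_{j+1}}$. As $\omega$ is zero or a weight of $\Ad$, \eqref{bunch} gives $w_j\le C\kappa^{|i-j|}w_i$. Therefore
\[
t_n-s_n\le\sum_jw_j\big(Cd(x_j,y_j)^\alpha-Md_j^\alpha\big)
\le\sum_iw_id_i^\alpha\Big(C\sum_j(\kappa\lambda^\alpha)^{|i-j|}-M\Big)\le0
\]
for $M$ large. This contradiction proves the claim.

Let $u(x)$ be the supremum of $t_n$ over all sequences with $x_n=x$. Then $|u|\le C_0$. Changing the last point of a sequence gives $|u(x)-u(y)|\le Md(x,y)^\alpha$. Appending $fx$ gives $u(fx)\ge T_x(u(x))$.
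\end{proof}

We will also need a standard fact about linear groups.

\begin{lemma}\label{linear}
Let a connected amenable Lie group act irreducibly on a real vector space $V$ of finite dimension. Then the operators $|\det\gamma|^{-1/\dim V}\gamma$ form a relatively compact group. If $\dim V\ge2$, the only invariant closed convex cones are $\{0\}$ and $V$.
\end{lemma}
\begin{proof}
The image has a reductive Lie algebra. Its semisimple part is compact by amenability, and its centre lies in the commutant, which is $\bR$, $\mathbb C$ or $\mathbb H$. This gives the first claim. Any other invariant closed convex cone contains no line, by irreducibility. The average of one of its non-zero vectors over the compact group is then non-zero and spans an invariant line.
\end{proof}

We now turn to the main construction. Until Section \ref{proof-main} we assume:
\begin{center}
$V\cong\bR^d$ is a closed normal subgroup, and the induced extension by $\Gamma/V$ is transitive.
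\end{center}
We write $V$ additively when convenient, fix a Euclidean norm $\|\cdot\|$ on it, and put $\gamma\cdot v=\gamma v\gamma^{-1}$. Our approximate semigroup is
\[
\Lambda=\{\beta(n,x)\mid n\ge1,\ x\in X\}.
\]

Let $\delta>0$ be small. A \textit{$\delta$-chain} is a sequence with $z_{j+1}\in f_\beta W^u_\delta(z_j)$. By (H1) and induction,
\begin{equation}\label{shadow}
f_\beta^{j-n}z_n\in W^u_{\delta/(1-\lambda)}(z_j)\qquad(0\le j\le n).
\end{equation}
Letting $n\to\infty$ along a subsequence, we see that an infinite chain is followed by a true orbit within the same local leaves. A set $A\subset X\times\Gamma$ is \textit{$\delta$-invariant} if $f_\beta W^u_\delta(z)\subset A$ for all $z\in A$. This property is preserved by left translations. We denote by $\cR(A)$ the projection of $A$ to $\Gamma$.

\begin{lemma}\label{steer}
Given $\delta,\eta>0$ and a compact set $\cK\subset\Gamma$, there is $R$ with the following property. Let $A$ be $\delta$-invariant, with $\cR(A)\cap\cK\ne\emptyset$, and let $k\in\cK$.
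\begin{itemize}
\item[(i)] For every $y\in X$, the set $A$ contains a point $(y',wk\eps)$ with $d(y',y)<\eta$.
\item[(ii)] For every $\ell\in\Lambda$, the set $\cR(A)$ contains a point $wk\eps\ell\eps'$.
\end{itemize}
Here $w\in V$, $\|w\|\le R$ and $|\eps|,|\eps'|<\eta$.
\end{lemma}
\begin{proof}
Let $(x,g)\in A$, $Kd(x,y)\le\delta$ and $n\ge1$. Move along the unstable leaf to the point over $[x,y]$, and apply $f_\beta^n$. By \eqref{hol} we get a point
\begin{equation}\label{glue}
(y',\,g\eps\beta(n,y)\eps')\in A,\qquad d(y',f^ny)\le Kd(x,y),\quad|\eps|,|\eps'|\le Cd(x,y)^\alpha .
\end{equation}
Cover $X\times\cK$ by finitely many open sets $O_i$ of very small diameter. For each pair $i,j$, transitivity modulo $V$ gives $(y,k')\in O_i$, $n\ge1$ and $w'\in V$ such that
\[
k'\beta(n,y)=w'k'',\qquad(f^ny,k'')\in O_j .
\]
If $(x,g)\in A\cap O_i$, the second coordinate in \eqref{glue} equals $(\eps_0\cdot w')\,\eps_0k''\eps'$, where $\eps_0=g\eps k'^{-1}$. Both $\eps_0$ and $\eps'$ tend to $1$ with the diameters of the sets $O_i$. This proves (i), with $R$ twice the largest of the finitely many $\|w'\|$. Claim (ii) follows from (i), with a smaller $\eta$, and \eqref{glue}.
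\end{proof}

Let $U$ be the open unit ball around $1\in\Gamma$. For a non-empty $\delta$-invariant set $A$ put
\[
V_A=\{v\in V\mid vU\cap\cR(A)\ne\emptyset\}.
\]
By (i) this set is non-empty. It has the following form of the almost doubling property of \cite{F}.
\begin{quote}
(\textbf{B}) Given $\delta$, $\eta<1$ and a compact $\cK$, there is $R$ such that for all $A$, $v\in V_A$, $k\in\cK$ and $v_0\in V\cap\Lambda\cK^{-1}$, the set $V_A$ contains a point within distance $R$ of $v+(k\eps)\cdot v_0$, for some $|\eps|<\eta$.
\end{quote}
Indeed, let $v_0c\in\Lambda$ with $c\in\cK$. By (ii), applied to $v^{-1}A$, the set $\cR(A)$ contains
\[
vwk\eps v_0c\eps'=v'\,k\eps c\eps',\qquad v'=v+w+(k\eps)\cdot v_0 .
\]
The factor $k\eps c\eps'$ lies in a fixed compact set. Now apply (i) to $v'^{-1}A$, with the target $1$.

\begin{mydef}
The set $D$ of \textit{asymptotic directions} consists of all limits of $v_j/\|v_j\|$, where $v_j\in V$, $\|v_j\|\to\infty$, and $v_jc_j\in\Lambda$ for a bounded sequence $c_j\in\Gamma$.
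\end{mydef}

We begin with the case where the directions are well spread.

\begin{prop}\label{descent}
If $D$ is empty, or if $\Gamma\cdot D$ lies in no closed half-space through $0$, then $f_\beta$ is non-wandering.
\end{prop}
\begin{proof}
The non-wandering set is closed and invariant under left translations. So it is enough to show that its projection to $X$ is dense.

Suppose that $D=\emptyset$. For a dense set of $x$, the point $(x,1)$ is forward recurrent modulo $V$. Along its return times $\beta(n,x)$ is bounded modulo $V$, and hence bounded. So the forward orbit of $(x,1)$ accumulates at a point over $x$, and this point is non-wandering.

In the second case, compactness of the unit sphere gives $\theta>0$ and finitely many $k_i\in\Gamma$, $\xi_i\in D$ such that every unit vector $e$ satisfies $\langle k_i\cdot\xi_i,e\rangle\le-3\theta$ for some $i$. Let $\cK$ be a compact set containing the $k_i$ and the bounded sequences which define the $\xi_i$. Choose $\eta<1$ so that
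\[
\|(k_i\eps)\cdot\xi-k_i\cdot\xi_i\|\le\theta\qquad\text{whenever } |\eps|<\eta,\ \|\xi-\xi_i\|<\eta .
\]
Fix $\delta$ and take $R$ from (B). Then choose $v_i\in V\cap\Lambda\cK^{-1}$, with direction within $\eta$ of $\xi_i$, such that $\theta\|v_i\|\ge R+1$.

Let $A$ be a non-empty $\delta$-invariant set and let $0\ne v\in V_A$. Apply (B) to the pair $k_i,v_i$ which corresponds to $e=v/\|v\|$. We obtain $v'\in V_A$ with $\langle v'-v,e\rangle\le-1$ and $\|v'-v\|\le R'$, where $R'$ does not depend on $A$ or $v$. Hence
\[
\|v'\|^2\le\|v\|^2-2\|v\|+R'^2\le\|v\|^2-1\qquad\text{if }\|v\|\ge R'^2+1 .
\]
After finitely many steps we reach a point of $V_A$ of norm at most $R'^2+1$. By (i), for every $y\in X$ the set $A$ therefore meets a compact set $Z\subset\{x\mid d(x,y)\le\delta\}\times\Gamma$ which does not depend on $A$.

For any $z$, the end points of the $\delta$-chains of positive length from $z$ form a $\delta$-invariant set. Thus some infinite chain visits $Z$ infinitely often. By \eqref{shadow}, a true forward orbit accumulates at a point over the ball of radius $\delta+\delta/(1-\lambda)$ around $y$. Since $y$ and $\delta$ are arbitrary, we are done.
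\end{proof}

To treat the other case, fix a small $\delta$ and $x_0\in X$. Let $A_0$ be the set of all points on $\delta$-chains starting at $(x_0,1)$. Assume that $b$ is a non-zero linear functional on $V$ and $\omega:\Gamma\to\bR$ is a continuous homomorphism such that
\begin{equation}\label{eigen}
b(\gamma\cdot v)=e^{\omega(\gamma)}b(v)\quad(\gamma\in\Gamma,\ v\in V),\qquad b\ge0\text{ on }D .
\end{equation}

\begin{lemma}\label{cone}
The functional $b$ is bounded below on $V_{A_0}$.
\end{lemma}
\begin{proof}
By \eqref{shadow}, every $g\in\cR(A_0)\setminus\{1\}$ has the form $h\ell$, with $\ell\in\Lambda$ and $h$ in a fixed compact set. So for each $v\in V_{A_0}$ outside a bounded set there is such an $h$ with $h^{-1}\cdot v\in\Lambda\cK^{-1}$, where $\cK\ni1$ is a fixed compact set. The passage from $v$ to $h^{-1}\cdot v$ changes $\|v\|$ and $b(v)$ by positive factors bounded away from $0$ and $\infty$.

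Suppose that $b$ is unbounded below on $V_{A_0}$. Then it is unbounded below on $V\cap\Lambda\cK^{-1}$. Take $R$ from (B) with $\eta=1/2$. Choose $v_0\in V\cap\Lambda\cK^{-1}$ with $b(\eps\cdot v_0)\le-R\|b\|-1$ for all $|\eps|<\eta$. Starting from $0\in V_{A_0}$, apply (B) repeatedly with $k=1$ and this $v_0$. We obtain $v_j\in V_{A_0}$ with $b(v_j)\le-j$ and $\|v_j\|\le Cj$. The corresponding vectors $h_j^{-1}\cdot v_j$ have an asymptotic direction on which $b$ is negative. This contradicts \eqref{eigen}.
\end{proof}

\begin{prop}\label{obstruction}
Let $\Gamma$ be amenable and assume \eqref{eigen}. Then $\Gamma$ has an affine action in which every $v\in V$ acts as the translation by $b(v)$. If in addition $V=\Gamma$, or if $\Gamma/V$ is abelian and $\omega\ne0$, then $\beta$ is separated.
\end{prop}
\begin{proof}
Define
\[
F(g)=\sup\{b(v)\mid v\in V,\ v^{-1}gU\cap\cR(A_0)\ne\emptyset\}.
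\]
This function is lower semicontinuous, it is non-negative on $\cR(A_0)$, and $F(vg)=F(g)+b(v)$. By Lemma \ref{cone}, $F(1)$ is finite. Let $k$ range over a compact set. If $\cR(A_0)$ meets $v^{-1}gU$, then by (i) it meets $v^{-1}gwkU=(v-g\cdot w)^{-1}gkU$ for some $\|w\|\le R$. Thus $F(gk)\ge F(g)-Ce^{\omega(g)}$. Using $k^{-1}$ as well, we find that $F$ is finite everywhere, and that for each compact $\cK$
\begin{equation}\label{lip}
|F(gk)-F(g)|\le C_{\cK}\,e^{\omega(g)}\qquad(g\in\Gamma,\ k\in\cK).
\end{equation}
Let $B(k)$ be the value of a right invariant mean on the bounded function $g\mapsto e^{-\omega(g)}(F(gk)-F(g))$. Then
\[
B(kk')=B(k)+e^{\omega(k)}B(k'),\qquad B(v)=b(v)\quad(v\in V),
\]
and $B$ is bounded on compact sets. For fixed $j$ and $k$ close to $1$ we have $|B(k^j)|\ge j|B(k)|/2$, so $B$ is continuous. Hence $\rho(g)t=e^{\omega(g)}t+B(g)$ is the required action.

The function $G=F-B$ descends to $\Gamma/V$ and also satisfies \eqref{lip}. We claim that under the additional assumption
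\[
|G(g)|\le C(1+e^{\omega(g)}).
\]
If $V=\Gamma$, then $G$ is constant. Otherwise choose $a$ with $\omega(a)=-1$. By \eqref{lip}, $G(ga^j)$ converges to a limit within $Ce^{\omega(g)}$ of $G(g)$. This limit is independent of $g$, because $G(ga^j)=G(a^jg)$ and $|G(a^jg)-G(a^j)|\le C_{\{g\}}e^{-j}$. The claim follows.

Since $F\ge0$ on $\cR(A_0)$, we get $\rho(g)C\ge-C$ for all $g\in\cR(A_0)$. By (ii), for each $\ell\in\Lambda$ the set $\cR(A_0)$ contains $k\ell k'$ with $k,k'$ in a fixed compact set. So \eqref{bound} holds for some $C_0$, and Lemma \ref{mane} applies.
\end{proof}

\subsection{\textbf{Proof of Theorem \ref{main}}}\label{proof-main}

If $\beta$ is reducible, then $(x,g)\mapsto\sigma(x)g^{-1}$ is a non-constant continuous invariant map. If $\beta$ is separated, then $(x,g)\mapsto\rho(g)u(x)$ is a non-constant continuous function which does not decrease along orbits. In both cases $f_\beta$ is not transitive.

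For the converse we use induction on $\dim\Gamma$, the trivial group being clear. Let $\beta$ be neither reducible nor separated. These properties pass to quotients. So the extension by $\Gamma/V$ is transitive for every non-trivial closed connected normal subgroup $V$. By Lemma \ref{brin}, it remains to prove that $f_\beta$ is non-wandering. Let $N$ be the identity component of the common kernel of all affine actions of $\Gamma$.

\medskip
\textit{Case 1: $N$ is non-trivial.} If $N$ is semisimple, it is compact by amenability. Otherwise the last non-trivial term of the closed derived series of its radical is a connected abelian group, normal in $\Gamma$. Its maximal torus is normal as well. Hence $N$ contains a non-trivial closed connected subgroup $V$, normal in $\Gamma$, which is either compact or a vector group on which $\Gamma$ acts irreducibly.

If $V$ is compact, the argument for $D=\emptyset$ in Proposition \ref{descent} shows that $f_\beta$ is non-wandering. Let $V$ be a vector group, and suppose that Proposition \ref{descent} does not apply. Then the closed convex cone generated by $\Gamma\cdot D$ is invariant, non-zero and proper. By Lemma \ref{linear}, $\dim V=1$, and so \eqref{eigen} holds for some $b$. Proposition \ref{obstruction} gives an affine action which is non-trivial on $V$. This is impossible, as $V\subset N$.

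\medskip
\textit{Case 2: $N$ is trivial.} Finitely many affine actions then define a homomorphism $\Gamma\to\Aff^s$ with discrete kernel. Connected Lie subgroups of a simply connected solvable group are closed and simply connected, so this is a closed embedding. If $\Gamma$ is abelian, it is a vector group and we put $V=\Gamma$. Otherwise put $V=[\Gamma,\Gamma]$. This is a subspace of the translation group $\bR^s$, and $\Gamma$ acts on it diagonally, by real exponentials of non-zero weights.

Suppose again that Proposition \ref{descent} does not apply. Then the functionals which are non-negative on $\Gamma\cdot D$ form a non-zero closed invariant cone. Apply to one of its non-zero elements the powers of some $\gamma\in\Gamma$ which separates the weights, and normalise. The limit is a weight vector in the cone, so it satisfies \eqref{eigen}. By Proposition \ref{obstruction}, $\beta$ is separated, contrary to our assumption. \qed

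\subsection{\textbf{Proof of Proposition \ref{poly}}}

By the theorem of Guivarc'h \cite{Gu} and Jenkins \cite{Je}, $\Gamma$ has polynomial growth if and only if all eigenvalues of all $\Ad g$ have modulus one. Such a group is amenable. By Lemma \ref{linear}, $\Ad$ is then block triangular with orthogonal diagonal blocks, so $\|\Ad\beta(n,x)\|$ grows at most polynomially.

Conversely, let $\beta$ be transitive and of subexponential growth, and let $g\in\Gamma$. There are $x$ and $n\ge1$ with $f^nx$ arbitrarily close to $x$ and $\beta(n,x)$ arbitrarily close to $g$. The closing lemma gives a point $q=f^nq$ which shadows this segment. Comparing both segments with that of $[x,q]$ by means of the holonomies, we get $\beta(n,q)=\eps\beta(n,x)\eps'$ with $\eps,\eps'$ close to $1$. The eigenvalues of $\Ad\beta(n,q)$ have modulus one by subexponential growth. Hence so do those of $\Ad g$. \qed

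\subsection{\textbf{Proof of Corollary \ref{nil}}}

Transitivity passes to quotients. Conversely, assume that the abelianised cocycle is transitive. By Proposition \ref{poly}, Theorem \ref{main} applies. Every affine action of $\Gamma$ is by translations, so $\beta$ is not separated. If $\beta$ reduces to $L$, then $L$ has dense image in the abelianisation. We show that $L=\Gamma$ by induction on the nilpotency class. Let $Z$ be the closure of the last non-trivial term of the lower central series. By induction $LZ$ is dense. As $Z$ is central, $[L,L]$ is dense in $[\Gamma,\Gamma]$, and so $L=\Gamma$. \qed

\subsection{\textbf{Proof of Corollary \ref{semi}}}

The conditions are clearly necessary, so assume that they hold. Let $X$ be a linear horseshoe coded by the full shift on $S$, with an element repeated if $|S|=1$. Put $\beta(x)=x_0$ and $\alpha=1$, and take the horseshoe so strongly hyperbolic that $\beta$ is bunched.

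If $\beta$ is separated by $\rho$ and $u$, then the orbit of $\max|u|$ under the monoid generated by $\rho(S)$ is bounded below. Its infimum $t$ satisfies $\rho(s)t\ge t$ for all $s\in S$, which is excluded.

Suppose that $\beta$ is reducible. If $x_j=y_j$ for all $j\ge0$, then $\sigma(f^nx)=\sigma(f^ny)\eps_n$ with $|\eps_n|\le C\lambda^n$. So $\sigma(x)=\sigma(y)\beta(n,x)\eps_n\beta(n,x)^{-1}$, and \eqref{bunch} gives $\sigma(x)=\sigma(y)$. The same holds if $x_j=y_j$ for all $j<0$. Hence $\sigma$ is constant, and $S$ lies in a conjugate of $L$, which is excluded too.

By Theorem \ref{main}, $f_\beta$ is transitive. Therefore $\Lambda$, which is the semigroup generated by $S$, is dense. \qed

\section{\textbf{Open and dense sets of transitive extensions}}

We examine the two obstructions in turn. In the first two lemmas $\Gamma$ is any connected Lie group, with Lie algebra $\mathfrak g$.

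\begin{lemma}\label{closed}
The separated cocycles form a closed subset of the bunched cocycles.
\end{lemma}
\begin{proof}
We use the standard fact that a real H\"older function with non-negative sums over all periodic orbits has Birkhoff sums bounded below. Indeed, any orbit segment can be closed up to a periodic orbit at a bounded cost. By Lemma \ref{mane}, $\beta$ is therefore separated if $\chi\circ\beta$ has non-negative periodic sums for some non-zero continuous homomorphism $\chi:\Gamma\to\bR$.

Let $\beta_j\to\beta$, where $\beta_j$ is separated by $\rho_j=(\omega,B_j)$. We may assume that $\omega$ does not depend on $j$. The possible $B$ form a space of finite dimension. After conjugating $\rho_j$ in $\Aff$, we may assume that $B_j$ lies on the unit sphere of a fixed complement to the functions $t(1-e^\omega)$, $t\in\bR$, and that $B_j\to B$. Then $(\omega,B)$ has no fixed point. If $\omega=0$, the periodic sums of $B\circ\beta$ are non-negative, and we are done.

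Let $\omega\ne0$. Let $C_j$ be the least constant for which $\rho_j$ and $\beta_j$ satisfy \eqref{bound}. It exists, since the supremum norm of any separating function is such a constant. If $C_j$ has a bounded subsequence, then $\beta$ satisfies \eqref{bound} and is separated. Otherwise apply Lemma \ref{mane} to the actions $(\omega,B_j/C_j)$, whose least constant is $1$. We get uniformly H\"older separating functions of supremum norm exactly $1$. A limit $u$ has norm $1$ and satisfies
\[
e^{\omega(\beta(x))}u(fx)\ge u(x).
\]
If $u(x)>0$, then $e^{\omega(\beta(n,x))}\ge u(x)$ for all $n\ge0$. The stable set of every periodic orbit is dense. So if $u$ is positive somewhere, all periodic sums of $\omega\circ\beta$ are non-negative. If $u$ is negative somewhere, backward orbits show in the same way that they are all non-positive. In both cases $\beta$ is separated.
\end{proof}

The next proof perturbs the cocycle near a periodic orbit, in the spirit of \cite{FP,FMT}.

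\begin{lemma}\label{generic}
The cocycles which are not reducible contain an open and dense subset of the bunched cocycles.
\end{lemma}
\begin{proof}
Let $p\in X$ have least period $m$. We work in a chart with $p=0$, and put $J=D_pf^m$. As $X$ is infinite, the local stable and unstable sets of $p$ contain points other than $p$. Their iterates approach $p$ at every scale, up to a bounded factor. So there are $r_n\to0$, with $r_{n+1}/r_n\to0$, and points $x_n\in W^s_{r_0}(p)$, $y_n\in W^u_{r_0}(p)$ such that
\[
x_n/r_n\to a\in E^s_p\setminus\{0\},\qquad y_n/r_n\to a'\in E^u_p\setminus\{0\}.
\]
Put $z_n=[x_n,y_n]$. Local stable and unstable manifolds vary continuously in the $C^1$ topology, so $z_n/r_n\to a+a'$.

Split $\mathbb N$ into infinite sets $I_i$, $1\le i\le\dim\Gamma$, and choose a free ultrafilter on each. Let $\lim_i$ denote the corresponding limit. For an $\alpha$-H\"older function $\psi$ defined near $p$ in $X$, and $k\in\bZ$, put
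\[
\Delta^i_k\psi=\lim\nolimits_i\ r_n^{-\alpha}\big(\psi(f^{mk}z_n)-\psi(f^{mk}x_n)-\psi(f^{mk}y_n)+\psi(p)\big).
\]
For $k\ge0$ we pair $z_n$ with $y_n$ and $x_n$ with $p$. For $k<0$ we pair $z_n$ with $x_n$ and $y_n$ with $p$. By (H1) and (H2) this gives
\begin{equation}\label{delta}
\|\Delta_k^i\psi\|\le C\lambda^{m\alpha|k|}\|\psi\|_{C^\alpha}.
\end{equation}
Moreover $\Delta^i_k\psi=0$ if $\psi(x)=O(d(x,p)^{2\alpha})$. Write $g=\beta(m,p)$ and $\beta(m,x)=\exp(\psi_\beta(x))g$ near $p$, and define
\[
\Psi_i(\beta)=\sum_{k\in\bZ}\Ad(g^k)\,\Delta^i_k\psi_\beta\ \in\mathfrak g .
\]
By \eqref{bunch} and \eqref{delta} the series converges locally uniformly, so $\Psi_i$ is continuous. Hence the set $\mathcal O$ of bunched cocycles for which the $\Psi_i(\beta)$ form a basis of $\mathfrak g$ is open.

We show that no $\beta\in\mathcal O$ is reducible. Suppose that $\beta$ reduces to $L$, with Lie algebra $\mathfrak l$. After conjugating $L$ we have $\sigma(p)=L$, and so $g\in L$. Near $p$ write $\sigma(x)=L\exp s(x)$, with $s$ an $\alpha$-H\"older function and $s(p)=0$. The identity $\sigma(f^mx)=\sigma(x)\beta(m,x)$ gives
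\[
\psi_\beta(x)\equiv\Ad(g)s(f^mx)-s(x)+O(d(x,p)^{2\alpha})\pmod{\mathfrak l}.
\]
Thus $\Delta^i_k\psi_\beta\equiv\Ad(g)\Delta^i_{k+1}s-\Delta^i_ks$. Since $\Ad(g)$ preserves $\mathfrak l$, the series telescopes modulo $\mathfrak l$, and $\Psi_i(\beta)\in\mathfrak l$ for all $i$. So $L=\Gamma$, a contradiction.

It remains to show that $\mathcal O$ is dense. The point $a+a'$ is at positive distance from the set
\[
E^s_p\cup E^u_p\cup\{J^k(a+a')\mid k\ne0\}.
\]
Let $c$ be a third of this distance. After discarding finitely many $n$, the balls of radius $cr_n$ around $z_n$ are disjoint and close to $p$. The functions
\[
\phi_i(x)=\sum_{n\in I_i}\max(0,\,cr_n-\|x-z_n\|)^\alpha
\]
are $\alpha$-H\"older. Fix $k$ and let $n$ be large. Since $r_{n+1}/r_n\to0$, the points $f^{mk}x_n$, $f^{mk}y_n$, $f^{mk}z_n$ avoid the balls with index different from $n$. By the choice of $c$ they also avoid the ball with index $n$, except for $z_n$ itself when $k=0$. Hence $\Delta^j_k\phi_i$ equals $c^\alpha$ for $j=i$, $k=0$, and vanishes otherwise.

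For small $t_i\in\mathfrak g$ put $\beta_t=\exp(\sum_i\phi_it_i)\beta$. This does not change $g$, and $\psi_{\beta_t}=\psi_\beta+\sum_i\phi_it_i+O(d(x,p)^{2\alpha})$. Therefore $\Psi_i(\beta_t)=\Psi_i(\beta)+c^\alpha t_i$, and $\beta_t\in\mathcal O$ for suitable arbitrarily small $t_i$.
\end{proof}

\subsection{\textbf{Proof of Theorem \ref{conj}}}

Let $\mathcal U'$ be the set of bunched cocycles which are not separated. It contains $\mathcal U$, and it is open by Lemma \ref{closed}. Let $\mathcal O$ be the open dense set of Lemma \ref{generic}. Then $\mathcal O\cap\mathcal U'$ is open, and dense in $\mathcal U'$. By Theorem \ref{main} it consists of transitive cocycles. In particular it is contained in $\mathcal U$, and so it is dense in $\mathcal U$. \qed

\subsection{\textbf{Proof of Corollary \ref{smooth}}}

We use two results of \cite{FMT}. For a compact connected Lie group, a $C^r$ open and dense set of cocycles is transitive. For $\bR^d$, the same holds within the open set of cocycles whose periodic sums lie in no closed half-space through $0$.

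Let $\Gamma$ be simply connected and nilpotent. The projection from $C^r$ cocycles in $\Gamma$ to $C^r$ cocycles in $\Gamma/[\Gamma,\Gamma]=\bR^d$ is continuous and open. If the periodic sums of the projection lie in a half-space, then $\beta$ is separated, as noted in the proof of Lemma \ref{closed}. The claim now follows from Corollary \ref{nil}.

Let $\Gamma=SE(n)$ with $n\ge3$ odd, and let $p$ be a point of period $m$. For odd $n$, an open and dense set of elements of $SE(n)$ has no fixed point in $\bR^n$. So for a $C^r$ open and dense set of $\beta$, the induced $SO(n)$-extension is transitive and $\beta(m,p)$ has no fixed point. We show that such a $\beta$ is transitive. It is bunched by Proposition \ref{poly}, and it is not separated because $SE(n)$ is perfect.

Suppose that $\beta$ reduces to $L\ne\Gamma$. Then $L$ has dense image in $SO(n)$ and contains a conjugate of $\beta(m,p)$. The closed subgroup $L\cap\bR^n$ is $SO(n)$-invariant and proper, so it is trivial. Discrete groups of Euclidean isometries are virtually abelian by Bieberbach's theorem, so $L$ is not discrete. Its Lie algebra therefore maps onto a non-zero ideal of the simple algebra $\mathfrak{so}(n)$. Hence $L\cong SO(n)$ is compact and fixes a point of $\bR^n$, which is a contradiction. Theorem \ref{main} completes the proof. \qed

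\end{document}
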